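\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\De}{\Delta}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L^2}
\newcommand{\bE}{\mathbf E}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\bg}{\bar g}
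\newcommand{\hb}{\widehat\square}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\tz}{\tilde z}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{sym}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Einstein--Klein--Gordon equations in asymptotically AdS spaces]{The initial-boundary value problem for the Einstein--Klein--Gordon equations in asymptotically anti-de Sitter spaces without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and geometric uniqueness for the four-dimensional Einstein--Klein--Gordon equations with negative cosmological constant, with no symmetry or smallness assumptions. For every mass in the Breitenlohner--Freedman window we allow Dirichlet, Neumann, Robin and nonlinear boundary conditions at infinity. The proof uses twisted energy estimates, after the slowly decaying layers of the solution have been peeled off as functions of the unknown.
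\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the Einstein equations coupled to a scalar field,
\begin{equation}\label{EKG}
\Ric(g)=d\phi\otimes d\phi+V(\phi)\,g\,,\qquad \square_g\phi=V'(\phi)\,,
\end{equation}
on four-dimensional spacetimes that look like anti-de Sitter (AdS) space at infinity. The potential is a smooth even function,
\[
V(\phi)=-3+\tfrac12\mu\phi^2+\tfrac14\mu_4\phi^4+O(\phi^6)\,,
\]
and the Einstein--Klein--Gordon system is the case in which $V$ is a quadratic polynomial. We will show that initial data and boundary conditions at infinity determine a solution for a short time, uniquely up to diffeomorphisms.

The boundary conditions are easiest to describe on AdS space itself, whose metric is
\[
g=\frac{dx^2-(1+x^2/4)^2\,dt^2+(1-x^2/4)^2\,g_{\mathbb S^2}}{x^2}\,.
\]
Its conformal boundary $\{x=0\}$ is timelike. If we write $\mu=\De(\De-3)$, the solutions of $\square_g\phi=\mu\phi$ behave there like
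\[
\phi_-(t,\theta)\,x^{\De}+\phi_+(t,\theta)\,x^{3-\De}\,.
\]
In the Breitenlohner--Freedman window $-\frac94<\mu<-\frac54$, where we take $\frac12<\De<\frac32$, both branches have finite renormalized energy~\cite{BF}. One can then prescribe $\phi_-$ (Dirichlet), or $\phi_+$ (Neumann), or a relation $\phi_+=B(t,\theta,\phi_-)$. Affine functions $B$ give Robin conditions. Nonlinear ones describe multi-trace deformations in the AdS/CFT correspondence~\cite{Witten} and define the theories known as designer gravity~\cite{HH}. In all these cases the slow branch acts back on the metric at the relative order $x^{2\De}$~\cite{HMTZ}. When $\De<1$, the rescaled metric $x^2g$ is therefore not even of class $C^2$ up to the boundary.

The linear equation on a fixed background is well understood through the work of Holzegel~\cite{Holzegel}, Vasy~\cite{Vasy} and Warnick~\cite{Warnick}, who introduced twisted derivatives to handle Neumann and Robin conditions. Enciso and Kamran~\cite{EK15} combined twisted energies with Hardy inequalities and with a procedure that peels off the layers of the solution that are large at infinity. In this way they solved semilinear wave equations with data on the conformal boundary. For the vacuum Einstein equations, the boundary value problem was solved by Friedrich~\cite{Friedrich} in dimension four and by Enciso and Kamran~\cite{EK19} in higher dimensions; see~\cite{Souetre} for other reflecting boundary conditions. The conformal method of~\cite{Friedrich} has been extended to matter with tracefree stress tensor, such as the conformally invariant scalar field~\cite{CVK}.

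For a scalar field of general mass, the existence results that we know of require symmetry. Holzegel and Smulevici~\cite{HS} treated the spherically symmetric system with the homogeneous Dirichlet condition. Holzegel and Warnick~\cite{HW} treated it with Neumann and Robin conditions, in detail for $\De>\frac56$ and in outline for the rest of the window. Dunn and Warnick~\cite{DW} considered toroidal symmetry. In the introduction of~\cite{HW} it is pointed out that symmetry can be dispensed with for conformal matter, and that it is unclear whether the methods used in that case extend to general masses.

Here we remove the symmetry assumption. Theorems~\ref{T.exist} and~\ref{T.unique} give existence and geometric uniqueness for~\eqref{EKG} in the whole window $\frac12<\De<\frac32$, with an arbitrary smooth Dirichlet datum or an arbitrary smooth function $B$. They also cover the homogeneous Dirichlet condition for every $\mu\geq-\frac94$, which includes the massless field and the Breitenlohner--Freedman bound itself. The metric at infinity is prescribed freely, and the data need not be small. We work with smooth data that satisfy the corner conditions to all orders, so in spherical symmetry the results of~\cite{HS,HW} need much less regularity than ours.

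The method is a nonlinear version of that of~\cite{EK15}. There the large layers are computed from the boundary datum and subtracted, and the remainder is estimated in a twisted energy norm. Under a Robin condition this cannot be done, because $\phi_-$ is part of the unknown. We peel off the layers as functions of the unknown instead. That is, we write the fields as $\Psi(x,t,\theta,u)$, where $\Psi$ is an explicit truncated expansion that encodes the boundary condition, and we solve for~$u$. The coupling between the scalar field and the metric is too singular to be treated as an error when $\De<1$. The key point is that a Wronskian cancellation makes this coupling symmetric in the new variables, so that it becomes part of the twisted energy.

The cancellation takes place in a particular gauge, in which the boundary coordinates form a wave map and
\[
\square_g\,x^{-1}=2W(\phi)\,|dx^{-1}|_g\,,
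\]
up to source terms. Here $W$ is an approximate superpotential for $V$, a standard tool in positive energy theorems~\cite{Townsend,AHHM}. This gauge is modeled on the modified de Donder gauge with which Metsaev~\cite{Metsaev} decoupled the linearized equations on AdS. Dynamical twisting factors and renormalizations by powers of $\phi$ already appear, in spherical symmetry, in~\cite{HW}.

Section~\ref{S.defs} contains the definitions. In Section~\ref{S.ineq} we prove Hardy and Moser inequalities, and in Section~\ref{S.wave} we use them to solve a class of singular quasilinear systems near infinity (Theorem~\ref{T.wave}). The gauge is introduced in Section~\ref{S.gauge}. In Section~\ref{S.peel} we show that peeling turns the reduced equations into a system of that class (Theorem~\ref{T.peel}), and in Section~\ref{S.normal} that every solution can be written in peeled form. Existence and uniqueness are proved in Sections~\ref{S.exist} and~\ref{S.unique}.

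\section{Definitions and notation}\label{S.defs}

Let $\Sigma$ be a compact oriented three-manifold with boundary $S$. Let $x$ be a smooth function on $\Sigma$, positive in the interior, which is the first coordinate of a collar $[0,x_0)\times S$. We set $\cM_T:=[0,T]\times\Sigma$ and denote points of $\RR\times S$ by $y=(t,\theta)$. Greek indices are tangent to $\RR\times S$, while the indices $i,j,l,m$ also include~$x$. As $S$ is orientable, $\RR\times S$ has a global frame independent of~$t$. We identify tensors on the collar with their components with respect to this frame and~$\pd_x$.

We fix a smooth Lorentzian metric $h$ on $\RR\times S$ for which $\pd_t$ is timelike and the surfaces $\{t=\text{const}\}$ are spacelike. Its Ricci and scalar curvatures are $\Ric_h$ and $R_h$, and we put $e:=dx^2+h$.

A function that is smooth for $x>0$ is $\cO(x^r)$ if
\[
|(x\pd_x)^n\pd_y^\alpha F|\leq C_{n\alpha}\,x^r
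\]
near $x=0$ for all $n$ and $\alpha$. A function is \emph{flat} if it vanishes to infinite order at $t=0$. By the usual proofs, Borel's lemma and Seeley's extension theorem in the variable $t$ hold within the class $\cO(x^r)$. We will therefore regard given functions as defined for $|t|\leq1$. Integrating in $x$ shows that, for $r\neq\la$,
\begin{equation}\label{ODE}
(x\pd_x-\la)F=\cO(x^r)\quad\Longrightarrow\quad F=F_0(y)\,x^\la+\cO(x^r)
\end{equation}
with $F_0$ smooth. If $r<\la$, the first term can be absorbed into the second.

Throughout, $\De>\frac12$ is a fixed root of $\De(\De-3)=\mu$. We define
\[
W:=2+\tfrac12\De\phi^2+\tfrac14\beta(x)\,\phi^4\,,\qquad x\pd_x\beta+(4\De-3)\beta=\mu_4+\tfrac34\De^2\,,
\]
where $\beta$ is a constant if $\De\neq\frac34$ and a multiple of $\log x$ if $\De=\frac34$. Primes on $W$ denote derivatives in~$\phi$. Expanding in $\phi$ one finds
\begin{equation}\label{superpot}
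V=\tfrac12W'^2-\tfrac34W^2+x\pd_xW+\phi^6\,V_1\,,
\end{equation}
where $V_1$ is a polynomial in $\log x$ with coefficients smooth in~$\phi$.

\begin{definition}
Let $g$ be a Lorentzian metric for which the slices $\{t=\text{const}\}$ are spacelike and let $\phi$ be a function, both smooth on $\cM_T\setminus\{x=0\}$. The pair $(g,\phi)$ is \emph{asymptotically AdS}, with boundary metric~$h$, if $\bg:=x^2g$ and $\phi$ satisfy
\[
\bg=e+\cO(x)\,,\qquad \bg_{x\mu}=\cO(x^2)\,,\qquad \phi=\cO(x^\De)\,.
\]
\end{definition}

These conditions leave room for the terms of order $x^{2\De}$ mentioned in the Introduction. Let $\nu$ be the $g$-unit normal of the level sets of $x$, with $\nu x>0$. For $\De<\frac32$ the \emph{boundary values} of $\phi$ are
\[
\phi_-:=\lim_{x\to0}x^{-\De}\phi\,,\qquad \phi_+:=\lim_{x\to0}\frac{\nu\phi-W'}{(3-2\De)\,x^{3-\De}}\,.
\]
We will see in Proposition~\ref{P.expansion} that they exist for every asymptotically AdS solution. When $x$ is a geodesic defining function and $\De\neq\frac34$, they are the coefficients of $x^\De$ and $x^{3-\De}$ in the expansion of~$\phi$. We consider three boundary conditions:
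\begin{itemize}
\item[(R)] $\frac12<\De<\frac32$ and $\phi_+=B(y,\phi_-)$, where $B$ is a given smooth function on $(\RR\times S)\times\RR$.
\item[(D)] $\frac12<\De<\frac32$ and $\phi_-=f(y)$, where $f$ is a given smooth function.
\item[(F)] $\De\geq\frac32$, with no further condition.
\end{itemize}
In case (F) the fall-off $\phi=\cO(x^\De)$ is itself the homogeneous Dirichlet condition.

The \emph{initial data} of a pair are the metric and second fundamental form that it induces on $\{t=0\}$, together with $\phi$ and its normal derivative there.

\begin{definition}\label{D.compatible}
Initial data are \emph{compatible} with $h$ and with the boundary condition if they are induced by an asymptotically AdS pair that satisfies~\eqref{EKG} and the boundary condition to infinite order at $t=0$. Here the limits $\phi_\pm$ are taken in each Taylor coefficient in~$t$.
\end{definition}

This is the geometric form of the constraint equations and of the corner conditions of all orders. It is plainly necessary for the existence of an asymptotically AdS solution.

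A diffeomorphism $\Phi=(\tx,\ty)$ between neighborhoods of $\{t=0\}$ in $\cM_T$, smooth for $x>0$, is \emph{admissible} if
\[
\tx=x+\cO(x^2)\,,\qquad \ty=y+\cO(x^3)
\]
in local coordinates. Admissible maps preserve the class of asymptotically AdS pairs. They also preserve $\phi_\pm$. Indeed, replacing $x$ by $\tx$ changes $\nu\phi$ by $\cO(x^{3+\De})$, and it changes $W'$ only if $\De=\frac34$, by $\cO(x\phi^3)$.

Away from $x=0$ we use two classical facts, for which we refer to~\cite{Ringstrom}. A system of quasilinear wave equations with scalar principal part and smooth data has a smooth local solution, unique in the domain of dependence. Two smooth solutions of~\eqref{EKG} with the same initial data are related, in some neighborhood of the initial hypersurface, by an isometry that fixes this hypersurface and matches the scalar fields.

\section{Inequalities for twisted derivatives}\label{S.ineq}

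In this section and the next one we work on a thin collar $(0,x_1)\times S$ with an unknown $u=(u^I)$. We fix $\si\in(\frac12,1]$ and a diagonal matrix $\La$ with entries $\la_I\geq\si$. The twisted derivatives are
\[
\bD_xu:=\pd_xu-\frac{\La u}x\,,\qquad \bD_\mu u:=\pd_\mu u\,.
\]
Let $\bL:=L^2((0,x_1)\times S,\,x^{-2}\,dx\,d\theta)$. The formal adjoints are given by $-\bD_x^*=\pd_x+(\La-2)/x$ and by the divergence in~$y$. Observe that $x^\si\in\bL$. We write $Z^\alpha$ for products of vector fields taken from $\pd_t$ and a finite family spanning the tangent spaces of $S$, and set
\[
\|u\|_{\bE}^2:=\|u\|_{\bL}^2+\sum_i\|\bD_iu\|_{\bL}^2\,,\qquad
\|u\|_m^2:=\sum_{|\alpha|\leq m}\int_{-1}^t\|Z^\alpha u\|_{\bE}^2\,dt'\,.
\]
The first norm is taken at a fixed time, and no condition is imposed at $x=0$ beyond its finiteness. The second is taken up to a time $t\in[0,1]$, which is $T$ unless we say otherwise.

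The quantities that will be bounded pointwise are
\begin{equation}\label{w}
w^I:=x^{-\ell_I}u^I\,,\qquad \eta:=x^{-3/2}\,\bD_xu\,,\qquad \bu:=(w,\pd_yw,\eta)\,,
\end{equation}
where $\ell_I:=\min(\la_I,1+\si)$. They satisfy
\begin{equation}\label{dw}
x\pd_xw^I=(\la_I-\ell_I)\,w^I+x^{5/2-\ell_I}\eta^I\,.
\end{equation}
As in~\cite{Warnick,EK15}, the basic estimates are Hardy inequalities for the inverses of $\bD_x$ and $\bD_x^*$.

\begin{lemma}\label{L.Hardy}
The following statements hold:
\begin{enumerate}
\item $\|x^\si w\|_{\bL}+\sup_x x^{-1/2}\|u(x,\cdot)\|_{L^2(S)}\leq C(\|u\|_{\bL}+\|\bD_xu\|_{\bL})$.
\item If $|\eta|\leq c\,x^{-r}$ with $r\geq0$ and $|u|\leq c$ at $x=x_1$, then $|w|\leq Cc\,x^{-\max(r-1/4,\,0)}$.
\item The operator $\cA F:=x^{2-\La}\int_0^x s^{\La-2}F(s)\,ds$ maps $\cO(x^\si)$ to $\cO(x^{1+\si})$, and
\[
|\cA F(x)|\leq Cx^{3/2}\Big(\int_0^{x_1}|F|^2s^{-2}\,ds\Big)^{1/2}\,.
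\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take one component and put $v:=x^{-\la}u$, so that $\pd_xv=x^{-\la}\bD_xu$. For $\kappa>-1$, Hardy's inequality gives
\[
\int_0^{x_1} x^\kappa v^2\,dx\leq C\int_0^{x_1} x^{\kappa+2}(\pd_xv)^2\,dx+Cv(x_1)^2\,.
\]
We apply it with $\kappa=2(\la-\ell+\si-1)$ and use that $\ell\leq1+\si$. This bounds the first term in~(i). The second term and~(ii) follow by integrating $\pd_xv$ from $x_1$ to $x$, using $\la>\frac12$ and $\ell\leq2$. Part~(iii) follows from the Cauchy--Schwarz inequality and $\la>\frac12$.
\end{proof}

We will deal with functions of $(x,y,\bu)$, where $\bu$ is regarded as an independent variable. They are only required to be defined, on each bounded set of values of $\bu$, for small enough~$x$. We say that such a function is $\cO(x^r)$ if all its derivatives with respect to $x\pd_x$, $y$ and $\bu$ are bounded by $Cx^r$ there. We denote by $\cS^r$ the functions of order $\cO(x^r)$ that depend only on $(x,y,w)$.

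\begin{definition}
A function $F(x,y,\bu)$ is \emph{tame} if it is $\cO(x^\si)$ and its first derivatives with respect to the entries of $\bD_iu$ are $\cO(1)$. The second condition means that $\pd F/\pd(\pd_\mu w^I)=\cO(x^{\ell_I})$ and $\pd F/\pd\eta=\cO(x^{3/2})$. We denote the set of tame functions by $\cT$, and write $F_1\equiv F_2$ when $F_1-F_2\in\cT$.
\end{definition}

We will use the following rules without comment. The set $\cT$ contains $\cS^\si$ and the entries of $\bD_iu$. It is an ideal of the ring $\cS^0+\cT$. By~\eqref{dw}, the total derivatives $\pd_i$ map $\cS^{1+\si}$ into~$\cT$.

\begin{proposition}\label{P.Moser}
Let $F$ be tame, and suppose that $|\bu|$ and $|\bu'|$ are bounded by a fixed constant. Then
\begin{gather*}
\sum_{|\alpha|\leq m}\int_{-1}^t\|Z^\alpha[F(\bu)]\|_{\bL}^2\,dt'\leq C_m(1+\|u\|_m^2)\,,\\
\|F(\bu)-F(\bu')\|_{\bL}\leq C\|u-u'\|_{\bE}\,.
\end{gather*}
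\end{proposition}

\begin{proof}
Give the entries $w^I$, $\pd_\mu w^I$ and $\eta^I$ the weights $\si$, $\ell_I$ and $\frac32$. List them as $\bu_1,\bu_2,\dots$, in such a way that their weights $r_1,r_2,\dots$ do not decrease. By Lemma~\ref{L.Hardy}, $\|x^{r_n}\bu_n\|_{\bL}\leq C\|u\|_{\bE}$. Since $\pd F/\pd\bu_n=\cO(x^{r_n})$, this proves the second estimate.

Switching on the entries one at a time, we can write
\[
F=F|_{\bu=0}+\sum_n x^{r_n}F_n(x,y,\bu_1,\dots,\bu_n)\,,\qquad F_n=\cO(1)\,.
\]
For each fixed $x$, the usual Moser estimate on $(-1,t)\times S$ (see~\cite[Chapter~13]{Taylor}) gives $\|F_n\|_{H^m}\leq C(1+\sum_{n'\leq n}\|\bu_{n'}\|_{H^m})$. Multiply by $x^{r_n}$, use that $r_n\geq r_{n'}\geq\si$, and integrate in~$x$.
\end{proof}

\section{Quasilinear waves at infinity}\label{S.wave}

We next solve systems of the form
\begin{equation}\label{system}
-\bD_i^*\big(G^{ij}(x,y,w)\,\bD_ju\big)=F(x,y,\bu)\,,
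\end{equation}
where $F$ is tame and the $G^{ij}=G^{ji}$ are symmetric matrices. Setting $\bar\ell_J:=\min(\ell_J,\frac32)$, we assume that
\begin{equation}\label{hyp}
G^{ij}-e^{ij}G_0\in\cS^{\varepsilon}\,,\qquad G^{x\mu}\in\cS^1\,,\qquad
\frac{\pd G^{ij}_{IJ}}{\pd u^K}\in\cS^{-\bar\ell_J}\,,
\end{equation}
for some $\varepsilon>0$ and some constant positive definite matrix $G_0$. Since $\bD_ju^J=\cO(x^{\bar\ell_J})$, the last condition is used through its consequence
\begin{equation}\label{Gtame}
x^{\bar\ell_J}G^{ij}_{IJ}\in\cT\,,\qquad x^{\bar\ell_J}Z\big[G^{ij}_{IJ}\big]\in\cT\,.
\end{equation}
The first condition ensures that, for bounded $w$ and small $x_1$, the matrix $-G^{tt}$ and the block of $(G^{ij})$ with spatial indices are uniformly positive definite.

To recognize such systems we will use the following identity. If $k^{ij}=e^{ij}+\cO(x)$ is scalar and $D$ is the Levi-Civita connection of~$e$, then
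\begin{equation}\label{untwist}
-\bD_i^*(k^{ij}\bD_ju)=k^{ij}D_iD_ju-\frac2x\,\pd_xu-\frac{\La(\La-3)}{x^2}\,u+\cdots\,,
\end{equation}
where the dots are linear in $\pd_iu$ and $u/x$, with coefficients that are linear combinations of $k$, $Dk$ and $(k-e^{-1})/x$.

We begin with the linear theory. Let $u$, $\Pi^i$ and $F$ vanish for $t<0$. We say that $-\bD_i^*\Pi^i=F$ holds \emph{weakly} if
\[
\int_0^T\big(\langle\Pi^i,\bD_iv\rangle_{\bL}+\langle F,v\rangle_{\bL}\big)\,dt=0
\]
whenever $\|v\|_0<\infty$ and $v$ vanishes near $t=T$. Test functions that equal $x^\La v_0(y)$ near $x=0$ are allowed. Hence, if $F$ and the tangential derivatives of $\Pi^\mu$ are square integrable, a weak solution satisfies
\begin{equation}\label{flux}
\Pi^x=\cA\big(F+\bD_\mu^*\Pi^\mu\big)\,.
\end{equation}

\begin{lemma}\label{L.linear}
Let $G^{ij}(x,y)$ have the symmetry and positivity properties above, with all the $Z^\alpha G^{ij}$ bounded. Suppose that $F$, $U^i$ and $u$ vanish for $t<0$.
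\begin{enumerate}
\item If $-\bD_i^*\Pi^i=F$ weakly, where $\Pi^i=G^{ij}\bD_ju+U^i$, and $\|u\|_1<\infty$, then
\[
\|u(t)\|_{\bE}^2\leq C\int_0^t\big(\|F\|_{\bL}^2+\|\pd_tU\|_{\bL}^2\big)\,dt'\,.
\]
The constant depends only on the positivity constants and on bounds for $G$ and $\pd_tG$. The same estimate holds for classical solutions with $\|u\|_1<\infty$ that vanish near $x=x_1$ and satisfy $x^{-2}\,\Pi^x\cdot\pd_tu\to0$ as $x\to0$.
\item If $U=0$ and all the $Z^\alpha F$ are in $L^2_t\bL$, there is a weak solution with $\|u\|_m<\infty$ for all~$m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Test the equation with $\pd_tu$. With $i,j$ spatial, this gives the time derivative of
\[
\tfrac12\big(-\langle G^{tt}\pd_tu,\pd_tu\rangle+\langle G^{ij}\bD_ju,\bD_iu\rangle\big)+\langle U^i,\bD_iu\rangle
\]
as a sum of terms bounded by $C\|u\|_{\bE}(\|u\|_{\bE}+\|F\|_{\bL}+\|\pd_tU\|_{\bL})$. The terms that contain $G^{ti}\bD_i\pd_tu$ cancel by symmetry. Gronwall's inequality yields~(i).

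For (ii) we use Galerkin's method~\cite{Lady}. As basis we take products of eigenfunctions of a Laplacian $\De_S$ on $S$ with a basis of the space of functions $v(x)$ such that $v,\bD_xv\in L^2(x^{-2}dx)$. The operators $\pd_t^n(1-\De_S)^{n'/2}$ preserve the Galerkin spaces and commute with $\bD_x$. Their commutators with $G^{ij}$ and $\pd_\mu$ only produce terms $U^i$ whose time derivative is bounded by $\|u\|_{n+n'}$. So~(i) bounds all the norms $\|\cdot\|_m$ of the approximations uniformly, and a weak limit is a solution.
\end{proof}

We call $u$ \emph{regular} if it is smooth for $x>0$ and $\bD_xu=\cO(x^{1+\si})$. By~\eqref{ODE}, a regular $u$ has $\bu=\cO(1)$ and
\begin{equation}\label{regular}
u^I=u^I_0(y)\,x^{\la_I}+\cO(x^{2+\si})\qquad\text{if }\la_I\neq2+\si\,.
\end{equation}

\begin{theorem}\label{T.wave}
Assume that~\eqref{hyp} holds and that $F$ is tame.
\begin{enumerate}
\item Let $u^\circ$ be regular and satisfy~\eqref{system} to infinite order at $t=0$. If $x_1$ and then $T$ are small enough, there is a regular solution $u$ on $[0,T]\times(0,x_1)\times S$ such that $u-u^\circ$ is flat.
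\item If $x_1$ is small enough, two regular solutions coincide whenever their difference is flat and vanishes near $x=x_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: The iteration.} Take $u-u^\circ$ as the new unknown. This adds $\bD_i^*(G^{ij}\bD_ju^\circ)$ to~$F$. The added term is tame, by~\eqref{Gtame} and because $G^{xj}\bD_ju^\circ\in\cS^{1+\si}$. The new $F|_{\bu=0}$ is flat, so we may subtract it from $F$ in the region $t<0$. Thus we can assume that $u^\circ=0$ and that $F|_{\bu=0}=0$ for $t\leq0$.

Fix $x_1$ so that the coefficients are defined and have the positivity properties for $|\bu|\leq1$. Set $u_0:=0$ and let $u_{n+1}$ be the weak solution, vanishing for $t<0$, of
\[
-\bD_i^*\big(G^{ij}(w_n)\,\bD_ju_{n+1}\big)=F(\bu_n)\,.
\]
We assume inductively that all the $Z^\alpha\bu_n$ are bounded and that
\begin{equation}\label{induction}
\|\bu_n\|_{L^\infty}+\|u_n\|_5\leq1\,.
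\end{equation}
Write $\Pi^i:=G^{ij}(w_n)\bD_ju_{n+1}$, so that
\begin{equation}\label{solveD}
\bD_xu_{n+1}=(G^{xx})^{-1}\big(\Pi^x-G^{x\mu}\pd_\mu u_{n+1}\big)\,.
\end{equation}
By~\eqref{flux}, Lemma~\ref{L.Hardy} and the Sobolev embedding in~$y$, both terms in the parentheses are bounded by $Cx^{3/2}$, together with their tangential derivatives. Hence all the $Z^\alpha\bu_{n+1}$ are bounded.

\emph{Step 2: Uniform bounds.} Commute the equation with $Z^\alpha$, $|\alpha|\leq m$, and apply Lemma~\ref{L.linear}. Apart from $Z^\alpha F(\bu_n)$ and from terms controlled by $\|u_{n+1}\|_m$, we have to estimate the products
\[
Z^{\alpha'}(ZG^{ij}_{IJ})\;Z^{\alpha''}\bD_ju_{n+1}^J\,,\qquad |\alpha'|+|\alpha''|\leq m\,.
\]
For fixed $x$, the Gagliardo--Nirenberg inequalities bound their norm in $L^2((-1,t)\times S)$ by
\[
C\|ZG\|_{L^\infty}\|\bD_ju_{n+1}\|_{H^m}+C\|\bu_{n+1}\|_{L^\infty}\big\|x^{\bar\ell_J}ZG^{ij}_{IJ}\big\|_{H^m}\,.
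\]
Integrating in $x$ and using~\eqref{Gtame} and Proposition~\ref{P.Moser}, we obtain
\begin{equation}\label{energy}
\frac d{dt}\|u_{n+1}\|_m^2\leq C_m\Big(\|u_{n+1}\|_m^2+(1+\|\bu_{n+1}\|_{L^\infty})^2(1+\|u_n\|_m^2)\Big)\,.
\end{equation}
The same product estimate bounds $m-1$ tangential derivatives of $F(\bu_n)+\bD_\mu^*\Pi^\mu$ in $L^2_t\bL$ by the square root of the right-hand side.

We now repeat the pointwise argument of Step~1 quantitatively, for $\eta_{n+1}$, $w_{n+1}$ and their first tangential derivatives. The Sobolev embedding costs two derivatives. We spend one more to gain a factor $T$, as a function that vanishes for $t<0$ satisfies $\|v\|_{L^2(0,T)}\leq T\|\pd_tv\|_{L^2(0,T)}$. The result is
\[
\|\bu_{n+1}\|_{L^\infty}\leq CT\big(1+\|u_{n+1}\|_5+\|\bu_{n+1}\|_{L^\infty}\big)\,.
\]
By~\eqref{energy}, also $\|u_{n+1}\|_5\leq CT^{1/2}(1+\|\bu_{n+1}\|_{L^\infty})$. So~\eqref{induction} propagates if $T$ is small. For this $T$, the inequality~\eqref{energy} then bounds $\|u_n\|_m$ uniformly in $n$, for every~$m$.

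The derivatives $Z^\alpha(w_n,\eta_n)$ are uniformly bounded too. To see this, argue by induction on $|\alpha|$ and suppose that $|Z^\alpha w_n|\leq Cx^{-r}$ for all~$n$. This is true for $r=\frac32$ by Lemma~\ref{L.Hardy}(i). Then~\eqref{solveD} gives $|Z^\alpha\eta_{n+1}|\leq Cx^{-r}$, and Lemma~\ref{L.Hardy}(ii) allows us to replace $r$ by $\max(r-\frac14,0)$. After finitely many steps we reach $r=0$.

\emph{Step 3: Convergence.} The difference $u_{n+1}-u_n$ solves the linear equation with source $F(\bu_n)-F(\bu_{n-1})$ and with
\[
U^i=\big(G^{ij}(w_n)-G^{ij}(w_{n-1})\big)\bD_ju_n\,.
\]
The quantities $x^{-\bar\ell_J}\bD_ju_n^J$ and their time derivatives are bounded. By~\eqref{Gtame} and Proposition~\ref{P.Moser}, the source and $\pd_tU$ are bounded in $\bL$ by $C\|u_n-u_{n-1}\|_{\bE}$. Therefore
\[
\|(u_{n+1}-u_n)(t)\|_{\bE}^2\leq C\int_0^t\|u_n-u_{n-1}\|_{\bE}^2\,dt'\,,
\]
and $u_n$ converges to a weak solution $u$ that satisfies all the above bounds.

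\emph{Step 4: Regularity.} Let $\widehat\Pi:=x^{-3/2}\Pi^x$. By~\eqref{solveD}, $\eta$ is an $\cO(1)$ function of $w$, $\pd_yw$ and $\widehat\Pi$. The identity~\eqref{dw} and the equation
\[
x\pd_x\widehat\Pi=(\tfrac12-\La)\widehat\Pi+x^{-1/2}(F+\bD_\mu^*\Pi^\mu)
\]
express $x\pd_x(w,\widehat\Pi)$ as an $\cO(1)$ function of finitely many tangential derivatives of $(w,\widehat\Pi)$. By induction, $(w,\widehat\Pi)=\cO(1)$. Thus $F+\bD_\mu^*\Pi^\mu=\cO(x^\si)$, and~\eqref{flux} and~\eqref{solveD} show that $u$ is regular. This proves~(i).

For (ii), extend the difference of the two solutions by zero to $t<0$. Its flux $\Pi^x$ is $\cO(x^{1+\si})$ and its time derivative is $\cO(x^\si)$. As $2\si>1$, Lemma~\ref{L.linear}(i) applies, and the estimate of Step~3 shows that the difference is zero.
\end{proof}

\section{The reduced equations}\label{S.gauge}

From now on $k:=\bg^{-1}$, and the symbols $\nabla$, $\square$, $\sharp$, $\flat$ refer to~$\bg$. We put $N:=\nabla x$ and, near the boundary,
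\begin{equation}\label{k}
k=p^2\,\pd_x\otimes\pd_x+2\,b\odot\pd_x+p^{-2}(h^{-1}+a)\,.
\end{equation}
Here $p>0$, the vector $b$ and the symmetric tensor $a$ are tangential, and $\odot$ is the symmetrized product. Thus $N=p^2\pd_x+b$ and $\nu=xN/p$.

Extend the connection $D$ of $e$ from a smaller collar to a torsion-free connection on $\cM_T$. Let $A:=\nabla-D$ and $\Gamma^i:=k^{jl}A^i_{jl}$. The \emph{gauge vector} of the pair $(g,\phi)$ is
\[
C:=\Gamma+\chi(x)\Big(\frac{2N}x+q\,\pd_x\Big)\,,\qquad q:=\frac{2p\,(p-W)}x\,,
\]
where the cutoff $\chi$ is supported in a thin collar and equals $1$ near $x=0$. All the formulas near the boundary refer to the region where $\chi=1$. There, with
\[
\hb:=k^{ij}D_iD_j+q\,\pd_x\,,
\]
we have $x^{-2}\square_g=\hb-C$ on functions, and
\begin{equation}\label{Cgeom}
C^x=\square_g\,x^{-1}-2W\,|dx^{-1}|_g\,,\qquad C^\mu=-x^{-2}\,\tau_g(y)^\mu\,,
\end{equation}
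where $\tau_g(y)$ is the tension field of the projection onto $(\RR\times S,h)$.

Given a vector field $H$, let $Y:=(C-H)^\flat$ and $E:=\Ric(g)-d\phi\otimes d\phi-Vg$. The \emph{reduced equations} are
\begin{equation}\label{reduced}
E=\sym\nabla Y-x^{-1}Y(N)\,\bg\,,\qquad \square_g\phi-V'=-x^2\,Y(\nabla\phi)\,.
\end{equation}
They coincide with~\eqref{EKG} when $C=H$.

\begin{lemma}
For $x>0$, \eqref{reduced} is a system of quasilinear wave equations for $(k,\phi)$. Near the boundary it reads
\begin{align}
\hb\phi={}&x^{-2}V'+H\phi\,,\label{redphi}\\
\hb k={}&2\langle A,A\rangle-2\mathsf R+2\nabla\phi\otimes\nabla\phi+2\,\pd_x\odot\nabla q-4x^{-2}N\otimes N\label{redk}\\
&-2x^{-2}(p^2-2pW-V)\,k+\cL_Hk+2x^{-1}H^xk\,.\notag
\end{align}
Here $\langle A,A\rangle^{ij}:=A^i_{lm}A^j_{l'm'}k^{ll'}k^{mm'}$, and $\mathsf R$ is a smooth function of $(y,k)$ that equals $\Ric_h^\sharp$ when $k=e^{-1}$.
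\end{lemma}

\begin{proof}
We use the standard identities
\begin{gather*}
\Ric(g)=\Ric(\bg)+2x^{-1}\nabla^2x+(x^{-1}\square x-3x^{-2}|N|^2)\,\bg\,,\\
\Ric(\bg)^{ij}=\tfrac12k^{lm}D_lD_mk^{ij}-\langle A,A\rangle^{ij}+\nabla^{(i}\Gamma^{j)}+\mathsf R^{ij}\,,
\end{gather*}
where $\mathsf R$ collects the terms with the curvature of~$D$. They give the first claim. Near the boundary, the definition of $C$ implies that $\square x=-C^x+2p^2/x+q$ and
\[
\nabla^{(i}\Gamma^{j)}+2x^{-1}\nabla^{(i}N^{j)}=\nabla^{(i}C^{j)}+\big(2x^{-2}N\otimes N+\tfrac12q\,\pd_xk-\pd_x\odot\nabla q\big)^{ij}\,.
\]
Substituting in~\eqref{reduced} and using $2\nabla^{(i}H^{j)}=-(\cL_Hk)^{ij}$, we get~\eqref{redk}. Equation~\eqref{redphi} follows from $x^{-2}\square_g=\hb-C$.
\end{proof}

\begin{lemma}\label{L.Bianchi}
If $(g,\phi)$ solves the reduced equations, then
\[
\square Y-\frac2x\,\nabla_NY+\frac2{x^2}\,Y(N)\,dx+\Big(\Ric(\bg)+\frac2x\,\nabla^2x-2\,d\phi\otimes d\phi\Big)(Y^\sharp,\cdot)=0\,.
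\]
\end{lemma}

\begin{proof}
The trace reversal of $E$ is $\widehat E=\sym\nabla Y+(x^{-1}Y(N)-\frac12\Div Y)\,\bg$. The Bianchi identity gives $\Div_g\widehat E=-(\square_g\phi-V')\,d\phi=x^2\,Y(\nabla\phi)\,d\phi$. On the other hand,
\[
x^{-2}\Div_g\widehat E=\Div\widehat E-2x^{-1}\widehat E(N,\cdot)+x^{-1}(\tr\widehat E)\,dx\,,
\]
where the operations on the right refer to $\bg$, and
\begin{align*}
\Div\widehat E&=\tfrac12\square Y+\tfrac12\Ric(\bg)(Y^\sharp,\cdot)+d\big(x^{-1}Y(N)\big)\,,\\
2\widehat E(N,\cdot)&=\nabla_NY+d(Y(N))-\nabla^2x(Y^\sharp,\cdot)+\big(2x^{-1}Y(N)-\Div Y\big)\,dx\,,\\
\tr\widehat E&=4x^{-1}Y(N)-\Div Y\,.
\end{align*}
The terms with $d(Y(N))$ and $\Div Y$ cancel, and the result follows.
\end{proof}

\section{Peeling off the slowly decaying layers}\label{S.peel}

For the rest of the paper we fix $\si$ with
\[
\tfrac12<\si<\min(1,\De)\,,\qquad\text{and also } \si<2-\De\ \text{ if }\De<\tfrac32\,.
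\]
The fields that decay slowly are $p-1$ and~$\phi$. For $\psi:=(p,\phi)$ we introduce the nonlinear twisted differential
\[
\Theta=(P,Q):=d\psi-\cW\,\frac{dx}x\,,\qquad \cW:=\Big(\om,\frac{W'}p\Big)\,,\qquad \om:=p-\frac W2\,.
\]
For an exact superpotential, $\Theta=0$ is the first-order equation of a flat domain wall. The function $\Psi$ below solves it approximately, with corrections due to the curvature of $h$ and to the fast branch of~$\phi$.

The new unknown is $u=(s,\zeta,u_b,u_a)$, with weights $\La=\diag(1,\la,2,3)$. The weight $\la$ and two auxiliary quantities $z,\tz$ depend on the boundary condition:
\[
\begin{array}{llll}
\text{(R)}&\la=\De\,,& z=\zeta\,,& \tz=x^{3-\De}B(y,x^{-\De}\zeta)\,,\\
\text{(D)}&\la=3-\De\,,& z=x^\De f(y)\,,& \tz=\zeta\,,\\
\text{(F)}&\la=\De\,,& z=\zeta\,,& \tz=0\,.
\end{array}
\]
Given a tangential vector field $b^\circ=\cO(x^2)$, we make the substitution
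\begin{equation}\label{ansatz}
\begin{aligned}
p&=1+s+c_0z^2+\tfrac14\De sz^2+c_2z^4+\tfrac12\De(1-\De)z\tz+\tfrac14x^2R_h\,,\\
\phi&=z-\De sz+c_1z^3+\tz\,,\\
b&=b^\circ+u_b\,,\qquad a=x^2\Ric_h^\sharp+u_a\,.
\end{aligned}
\end{equation}
Here $c_0:=-\De/(8\De-4)$, and $c_1,c_2$ are the solutions of
\[
(x\pd_x+2\De)\,c_1=\beta-\De c_0\,,\qquad (x\pd_x+4\De-1)\,c_2=-\tfrac12\De c_1-\tfrac18\beta
\]
that are affine in $\log x$. They are constants unless $\De=\frac34$. We abbreviate the first two lines of~\eqref{ansatz} as $\psi=\Psi(x,y,u)$. In formulas involving $\Psi$, the symbols $u$ and $\La$ stand for $(s,\zeta)$ and $\diag(1,\la)$.

In all three cases $s\in\cS^1$, $\tz\in\cS^{1+\si}$, and $z\in\cS^{\si'}$ for some $\si'>\si$. The operator $\cE:=x\pd_x+\La u\cdot\pd_u$ preserves each class $\cS^r$ and satisfies
\[
\cE s=s\,,\qquad \cE z=\De z\,,\qquad \cE\tz=(3-\De)\tz\,.
\]
We need the residual $\rho:=\cE\Psi-\cW(\Psi)$ and the $2\times2$ matrices
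\[
M:=\pd_\psi\cW\,,\qquad J:=\pd_u\Psi\,,\qquad K:=\pd_u(\cE\Psi)=\cE J+J\La\,.
\]
For such a matrix we write $J^*:=J^{\mathrm T}\diag(2,1)$. The last assertion of the next lemma is the Wronskian cancellation mentioned in the Introduction.

\begin{lemma}\label{L.Psi}
We have
\begin{equation}\label{rho}
\rho=\Big(\tfrac14x^2R_h+\tfrac12\De(3-2\De)z\tz\,,\ (3-2\De)\tz\Big)\mod\cS^{2+\si}\,,
\end{equation}
and
\[
(\cE+M-3)\rho\in\cS^{2+\si}\,,\qquad J^*K-K^*J\in\cS^1\,.
\]
\end{lemma}

\begin{proof}
Assign to $z$, $s$, $\tz$ and $x^2$ the degrees $\frac12$, $1$, $\frac32$ and~$2$. Every monomial of degree at least $\frac52$ is in $\cS^{2+\si}$. Logarithms only occur when $\De=\frac34$, multiplied by at least three factors $z$ or $\tz$, so they do not affect this statement. The terms of lower degree in the two components of $\rho$ are
\begin{align*}
\rho^p:\quad&\big[(2\De-1)c_0+\tfrac14\De\big]z^2+\big[\tfrac12\De^2-\tfrac12\De^2\big]sz^2+\big[\De(1-\De)+\tfrac12\De\big]z\tz\\
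&+\big[(x\pd_x+4\De-1)c_2+\tfrac12\De c_1+\tfrac18\beta\big]z^4+\tfrac14x^2R_h\,,\\
\rho^\phi:\quad&\big[-\De(1+\De)+\De^2+\De\big]sz+\big[(x\pd_x+2\De)c_1+\De c_0-\beta\big]z^3+(3-2\De)\tz\,.
\end{align*}
This gives~\eqref{rho}. In particular $\rho\in\cS^{1+\si}$. Next,
\[
M=\begin{pmatrix}1&-\frac12\De z\\-\De z&\De\end{pmatrix}\mod\cS^1\,.
\]
Since $\cE$ multiplies $x^2R_h$, $z\tz$ and $\tz$ by $2$, $3$ and $3-\De$, and since $z\rho^p\in\cS^{2+\si}$, the second claim follows.

Finally, we compute $J$ and $K$ modulo $\cS^1$. In cases (R) and (F), with $\varpi:=\pd_\zeta\tz\in\cS^{\varepsilon}$,
\[
J=\begin{pmatrix}1&2c_0z\\-\De z&1+\varpi\end{pmatrix},\qquad
K=\begin{pmatrix}1&4\De c_0z\\-\De(1+\De)z&\De+(3-\De)\varpi\end{pmatrix}.
\]
The matrix $J^*K-K^*J$ is antisymmetric. As $z\varpi\in\cS^1$, its off-diagonal entry is $[4(2\De-1)c_0+\De]\,z=0$ modulo $\cS^1$. In case (D),
\[
J=\begin{pmatrix}1&\frac12\De(1-\De)z\\-\De z&1\end{pmatrix},\qquad
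K=\begin{pmatrix}1&\frac32\De(1-\De)z\\-\De(1+\De)z&3-\De\end{pmatrix},
\]
and this entry is $[2\De(1-\De)-\De(3-\De)+\De(1+\De)]\,z=0$.
\end{proof}

\begin{theorem}\label{T.peel}
Suppose that
\begin{equation}\label{H}
H^x=\cO(x^{1+\si})\,,\qquad H^\mu=-\Big(\pd_x-\frac2x\Big)b^{\circ\mu}+\cO(x^{1+\si})\,.
\end{equation}
Under the substitution~\eqref{ansatz}, the reduced equations near the boundary are equivalent to a system of the form~\eqref{system}, with $F$ tame and with coefficients
\[
G^{ij}=k^{ij}\diag(J^*J,I,I)
\]
that satisfy~\eqref{hyp}.
\end{theorem}

\begin{proof}
\emph{Step 1: First derivatives.} We have $a,b\in\cS^{1+\si}$, so $Da$, $Db$, $a/x$ and $b/x$ are tame. Furthermore,
\begin{equation}\label{Theta}
\Theta_x=J\,\bD_xu+\rho/x\,,\qquad \Theta_\mu=J\,\bD_\mu u+\pd_\mu\Psi\,,
\end{equation}
where $\pd_\mu\Psi\in\cS^\si$ is taken at fixed~$u$. Hence $P$ and $Q$ are tame. Also $p-1$, $\om$ and $W'^2$ are in $\cS^1$, and $q+2/x\in\cS^0$. It follows that $dp\equiv x^{-1}\om\,dx$ and $Dk\in\cS^0+\cT$.

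\emph{Step 2: The right-hand side of~\eqref{redk}.} Modulo $\cT$, the tensor $A$ is that of the metric $p^{-2}dx^2+p^2h$ with $dp=x^{-1}\om\,dx$. Its nonzero components are $A^x_{xx}=-\om/(xp)$, $A^x_{\mu\nu}=-p^3\om h_{\mu\nu}/x$ and $A^\mu_{x\nu}=\om\delta^\mu_\nu/(xp)$. Therefore
\[
\langle A,A\rangle\equiv x^{-2}\om^2\big(4p^2\,\pd_x\otimes\pd_x+2p^{-2}h^{-1}\big)\,.
\]
Using the definition of $\Theta$, the identity~\eqref{superpot} and $x\pd_xW\in\cS^{2+\si}$, we find
\begin{align*}
2\nabla\phi\otimes\nabla\phi&\equiv2x^{-2}p^2W'^2\,\pd_x\otimes\pd_x+4x^{-1}pW'\,\pd_x\odot Q^\sharp\,,\\
2\,\pd_x\odot\nabla q&\equiv2x^{-2}\big(2p^2-4p\om+4\om^2-2W'^2\big)\,\pd_x\odot N-4x^{-1}pW'\,\pd_x\odot Q^\sharp\,,\\
x^{-2}(p^2-2pW-V)&\equiv x^{-2}\big(3\om^2-2p\om-\tfrac12W'^2\big)\,.
\end{align*}
The terms with $Q^\sharp$ need not be tame, but they cancel. We also have $\mathsf R\equiv\Ric_h^\sharp$. Because $H^\mu=\cO(x)$, all the terms with $H$ in~\eqref{redphi} and~\eqref{redk} are tame, except for $(\cL_Hk)^{x\mu}\equiv-\pd_xH^\mu$. So the three blocks of~\eqref{redk} are
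\begin{align*}
\hb(p^2)&\equiv x^{-2}p^2\big(10\om^2-4p\om-W'^2\big)\,,\\
\hb b^\mu&\equiv-2x^{-2}b^\mu-\pd_xH^\mu\,,\\
\hb\big(p^{-2}(h^{-1}+a)\big)&\equiv x^{-2}p^{-2}\big(-2\om^2+4p\om+W'^2\big)h^{-1}-2\Ric_h^\sharp\,.
\end{align*}
Since $k(dp,dp)\equiv x^{-2}p^2\om^2$, the first one says that
\begin{equation}\label{peq}
\hb p\equiv x^{-2}p\,\big(4\om^2-2p\om-\tfrac12W'^2\big)\,.
\end{equation}
It follows that $\hb(p^{-2})\equiv x^{-2}p^{-2}(-2\om^2+4p\om+W'^2)$. Subtracting $h^{-1}+a$ times this equation from the third block leaves $\hb a\equiv-2\Ric_h^\sharp$.

\emph{Step 3: The equations for $u_a$ and $u_b$.} We have $\hb(x^2\Ric_h^\sharp)\equiv-2\Ric_h^\sharp$. By~\eqref{H},
\[
(\hb+2x^{-2})\,b^{\circ\mu}\equiv\pd_x(\pd_x-2/x)\,b^{\circ\mu}\equiv-\pd_xH^\mu\,.
\]
Thus $\hb u_a\equiv0$ and $(\hb+2x^{-2})u_b\equiv0$. By~\eqref{untwist}, these equations have the required form, with weights $3$ and~$2$.

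\emph{Step 4: The equations for $p$ and $\phi$.} Let $L:=k^{ij}D_i\Theta_j+x^{-1}(M-2)\Theta_x$. Differentiating $d\psi=\Theta+\cW\,dx/x$ gives
\[
\hb\psi\equiv L+x^{-2}\big[p^2(M\cW-\cW+x\pd_x\cW)+2p(2\om-p)\cW\big]\,,
\]
where $\pd_x\cW$ is taken at fixed~$\psi$. Modulo $\cS^{2+\si}$, the first component of the bracket is $p(4\om^2-2p\om-\frac12W'^2)$. The second is $W'W''-\frac32WW'+p\,x\pd_xW'$, which equals $V'$ modulo $\cS^{2+\si}$ by~\eqref{superpot}. Hence~\eqref{peq} and~\eqref{redphi} together say that $L\equiv0$.

Now insert~\eqref{Theta}. The derivatives of $\pd_\mu\Psi$ only contribute tame terms, and so do the tangential derivatives of $\rho/x$. Moreover,
\[
\pd_x(\rho/x)=x^{-2}(\cE-1)\rho+x^{-1}(K-MJ)\,\bD_xu\,.
\]
Using Lemma~\ref{L.Psi} to discard $x^{-2}(\cE+M-3)\rho$, we obtain
\begin{equation}\label{L1}
J^*L\equiv J^*k^{ij}D_i(J\bD_ju)+x^{-1}(J^*K-2J^*J)\,\bD_xu\,.
\end{equation}
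On the other hand, the total derivative of $J$ is $\pd_iJ=x^{-1}\delta_i^x\,\cE J+\delta_i^\mu\,\pd_\mu J+\pd_uJ\,\bD_iu$, where $\pd_\mu J\in\cS^0$ is taken at fixed~$u$. Hence
\begin{multline}\label{L2}
-\bD_i^*(k^{ij}J^*J\,\bD_ju)\equiv J^*k^{ij}D_i(J\bD_ju)+x^{-1}(K^*J-2J^*J)\,\bD_xu\\
+k^{ij}(\pd_uJ^*\,\bD_iu)\,J\bD_ju\,.
\end{multline}
The last term is tame. Indeed, all the entries of $\pd_uJ$ are in $\cS^0$, except for $\pd_\zeta^2\Psi^\phi\in\cS^{3-3\De}+\cS^0$ in case~(R). That entry multiplies $\bD_i\zeta$ and the $\phi$-component of $J\bD_ju$. Both factors are $\cO(x^\De)$, and $3-2\De>0$.

By Lemma~\ref{L.Psi}, the expressions~\eqref{L1} and~\eqref{L2} differ by a tame term. As $J=I+\cS^\varepsilon$ is invertible, the equations for $\psi$ have the required form.

\emph{Step 5: The coefficients.} The first two conditions in~\eqref{hyp} hold with $G_0=\diag(2,1,I,I)$. By the description of $\pd_uJ$ just given, the derivatives $\pd G^{ij}_{IJ}/\pd u^K$ are in $\cS^0$, except in case~(R) when $I$, $J$ and $K$ all refer to~$\zeta$. That one is in $\cS^{3-3\De}+\cS^0\subset\cS^{-\De}$, and $\bar\ell_\zeta=\De$.
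\end{proof}

\section{The form of solutions near the conformal boundary}\label{S.normal}

We say that a pair is \emph{peeled} if it is given near the boundary by~\eqref{ansatz} with $u$ regular. In this section we show that this can always be arranged. For later use we weaken the hypothesis on $b$, and only assume that
\begin{equation}\label{weak}
k=e^{-1}+\cO(x)\,,\qquad b=\cO(x^{1+\si})\,.
\end{equation}
Then $\nu=xp\,\pd_x+\cO(x^{2+\si})\,\pd_y$. Let $\sS$ be the shape operator of the level sets of $x$ in the metric $g$, with the sign that makes $\sS=I+\cO(x)$. We set
\[
X:=\sS-\tfrac12W\,I\,,\qquad \Xi:=\nu\phi-W'\,.
\]

\begin{lemma}\label{L.kinematic}
If~\eqref{weak} holds and $\phi=\cO(x^\si)$, then
\begin{align}
X&=-xP_x\,I+\tfrac12xp\,(\pd_xa)(h^{-1}+a)^{-1}+\cO(x^{2+\si})\,,\label{K1}\\
C^x&=p\,(x^{-1}\tr X-P_x)+\cO(x^{1+\si})\,.\label{K2}
\end{align}
If in addition $a=\cO(x^2)$, then
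\begin{equation}\label{K3}
C^\mu=-(\pd_x-2/x)\,b^\mu+\cO(x^{1+\si})\,.
\end{equation}
In particular, the gauge vector of a peeled pair satisfies~\eqref{H}.
\end{lemma}

\begin{proof}
The metric $\gamma$ induced by $g$ on the level sets has inverse $x^2p^{-2}(h^{-1}+a-b\otimes b)$, and $\cL_\nu\gamma^{-1}=2\sS\gamma^{-1}$. This gives~\eqref{K1}. The $g$-gradient of $x^{-1}$ is $-(p/x)\,\nu$, so $\square_gx^{-1}=-\nu(p/x)+(p/x)\tr\sS$. Together with~\eqref{Cgeom}, this gives~\eqref{K2}.

If $v$ is the ratio of the volume forms of $\bg$ and $e$, then $\Gamma^i=-v^{-1}D_j(vk^{ij})$. When $a=\cO(x^2)$ we have $v=p^2(1+\cO(x^2))$, so $vk^{\mu\nu}=h^{\mu\nu}+\cO(x^2)$. This proves~\eqref{K3}.

For a peeled pair, \eqref{regular} gives $z\tz=\cO(x^3)$ and $u_a=\cO(x^{2+\si})$. By~\eqref{rho} and~\eqref{Theta},
\begin{equation}\label{normalized}
P_x=\tfrac14xR_h+\cO(x^{1+\si})\,.
\end{equation}
Then~\eqref{K1} gives $\tr X=\frac14x^2R_h+\cO(x^{2+\si})$, and the last claim follows from~\eqref{K2} and~\eqref{K3}.
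\end{proof}

\begin{proposition}\label{P.expansion}
Let $(g,\phi)$ solve~\eqref{EKG} and satisfy~\eqref{weak} and $\phi=\cO(x^\De)$. Then there are smooth functions $\phi_\pm(y)$, with $\phi_+=0$ if $\De\geq\frac32$, such that
\begin{gather*}
X=x^2\big(\Ric_h-\tfrac14R_h\,I\big)+\cO(x^{2+\si})\,,\\
\Xi=(3-2\De)\,\phi_+\,x^{3-\De}+\cO(x^{2+\si})\,,\qquad \phi=\phi_-\,x^\De+\cO(x^{\De+\varepsilon})\,.
\end{gather*}
\end{proposition}

\begin{proof}
The Ricci endomorphism of $\gamma$ is $x^2\Ric_h+\cO(x^3)$, and the lapse of the foliation is $1/(xp)$ with $\pd_yp=\cO(x)$. The tangential components of the Einstein equations and the equation for $\phi$ therefore read
\begin{align*}
\cL_\nu\sS-(\tr\sS)\,\sS+x^2\Ric_h&=V\,I+\cO(x^3)\,,\\
\nu(\nu\phi)-(\tr\sS)\,\nu\phi&=V'+\cO(x^{2+\De})\,.
\end{align*}
In terms of $X$ and $\Xi$, and by~\eqref{superpot}, they become
\begin{align*}
(x\pd_x-3)X-(\tr X)I&=-x^2\Ric_h+\cO(x^\De)\,\Xi+\cO(x)\,X+\cO(x^{2+\si})\,,\\
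(x\pd_x-3+\De)\,\Xi&=\cO(x^\De)\,X+\cO(x)\,\Xi+\cO(x^{2+\De})\,.
\end{align*}
The indicial roots of the first equation are $3$ and~$6$. To begin with, $X=\cO(x)$ and $\Xi=\cO(x^\De)$. We also have
\begin{equation}\label{phiODE}
(x\pd_x-\De)\phi=\Xi+\cO(x^{1+\De})\,.
\end{equation}

Suppose that $\De<\frac32$. Applying~\eqref{ODE} to the two equations alternately, we obtain first $\Xi=\cO(x^{1+\si})$, then $X=\cO(x^2)$, then the expansion of $\Xi$, and then that of~$X$.

If $\De\geq\frac32$, the second equation gives $\Xi=c(y)x^{3-\De}+\cO(x^{1+\De})$. Here $c=0$. For $\De>\frac32$ this is because $\Xi=\cO(x^\De)$. For $\De=\frac32$, \eqref{phiODE} would otherwise make $x^{-\De}\phi$ unbounded. The first equation now gives the expansion of $X$, and the second gives $\Xi=\cO(x^{2+\De})$.

In both cases the expansion of $\phi$ follows from~\eqref{phiODE}.
\end{proof}

By~\eqref{K2} and this proposition, a solution satisfies~\eqref{normalized} if and only if $C^x=\cO(x^{1+\si})$.

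\begin{proposition}\label{P.normal}
The following statements hold:
\begin{enumerate}
\item Every asymptotically AdS pair satisfies~\eqref{normalized} after an admissible change $(x,y)\mapsto(\tx,y)$. If two pairs differ by flat terms, so do the corresponding functions~$\tx$.
\item Let $(g,\phi)$ be as in Proposition~\ref{P.expansion}, and suppose that it satisfies the boundary condition and~\eqref{normalized}. Then $p$, $\phi$ and $a$ are given by~\eqref{ansatz} with $(s,\zeta,u_a)$ regular.
\item Suppose that an asymptotically AdS pair satisfies~\eqref{normalized}, and that it satisfies~\eqref{EKG} and the boundary condition to infinite order at $t=0$. Then it differs by flat terms from a peeled pair with $b^\circ=b$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Define $\varkappa$ by
\[
xp\,\pd_x\log\varkappa=-\tfrac12W+\tfrac14x^2R_h\,,\qquad x\varkappa\to1\ \text{ as }x\to0\,,
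\]
so that $\varkappa=x^{-1}(1+\cO(x))$. Then set
\[
\frac1{\tx}:=\varkappa+\int_0^x\frac\varkappa p\Big(\frac W2-1-\frac{x^2R_h}4\Big)\frac{dx}x\,.
\]
The integrand is $\cO(x^{2\si-2})$, so the integral converges and $\tx=x+\cO(x^2)$. We interpolate between $\tx$ and $x$ away from the boundary. By construction $xp\,\pd_x(1/\tx)=-\varkappa$. Hence the new function $p$ is $\tilde p=\tx\varkappa+\cO(x^3)$, and $\tx\tilde p\,\pd_{\tx}=(1+\cO(x^3))\,xp\,\pd_x$. Therefore
\[
\tx\,\pd_{\tx}\tilde p=\tilde p-\tfrac12W+\tfrac14\tx^2R_h+\cO(x^3)\,,
\]
which implies~\eqref{normalized}.

(ii) By~\eqref{K1} and Proposition~\ref{P.expansion}, $\pd_xa=2x\Ric_h^\sharp+\cO(x^{1+\si})$. So $u_a=\cO(x^{2+\si})$ is regular. Moreover,
\begin{equation}\label{psiODE}
x\pd_x\psi=\cW(\psi)+\big(\tfrac14x^2R_h,\ (3-2\De)\phi_+x^{3-\De}\big)+\cO(x^{2+\si})\,.
\end{equation}
The first component shows that $p=1+xs_0(y)+\cO(x^{1+\varepsilon})$. Let $u_0:=(xs_0,x^\De\phi_-)$ in cases (R) and (F), and $u_0:=(xs_0,x^{3-\De}\phi_+)$ in case~(D). Then $\bD_xu_0=0$, and the boundary condition says precisely that $z=x^\De\phi_-$ and $\tz=x^{3-\De}\phi_+$ at $u=u_0$. By~\eqref{rho}, $\Psi(u_0)$ also satisfies~\eqref{psiODE}.

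The difference $(d_1,d_2):=\psi-\Psi(u_0)$ has $d_1=\cO(x^{1+\varepsilon})$ and $d_2=\cO(x^{\De+\varepsilon})$, and
\begin{align*}
(x\pd_x-1)d_1&=\cO(x^\De)\,d_2+\cO(x^{2+\si})\,,\\
(x\pd_x-\De)d_2&=\cO(x^\De)\,d_1+\cO(x)\,d_2+\cO(x^{2+\si})\,.
\end{align*}
The initial bounds exclude the homogeneous solutions, so repeated use of~\eqref{ODE} gives $d_1,d_2=\cO(x^{2+\si})$. Since $J=I+\cS^\varepsilon$, the implicit function theorem provides, for small $x$, a solution $u=u_0+\cO(x^{2+\si})$ of $\Psi(u)=\psi$. It is regular.

(iii) The proofs of Proposition~\ref{P.expansion} and of~(ii) use the field equations only through~\eqref{ODE}, which can be applied to each Taylor coefficient in~$t$. So they show that the Taylor series of $\psi-\Psi(u_0)$ and of $a-x^2\Ric_h^\sharp$ have coefficients of order $\cO(x^{2+\si})$. We realize these series, and that of $u_0$, by Borel's lemma, and invert $\Psi$ as before. This defines a peeled pair near the boundary, which we join to the given pair with a cutoff in~$x$.
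\end{proof}

\section{Existence for the Einstein--Klein--Gordon equations}\label{S.exist}

\begin{theorem}\label{T.exist}
Fix the boundary metric $h$ and one of the boundary conditions {\rm(R)}, {\rm(D)} or {\rm(F)}. For all compatible initial data there are $T>0$ and an asymptotically AdS solution of~\eqref{EKG} on $\cM_T$, with boundary metric $h$, that has these initial data and satisfies the boundary condition.
\end{theorem}

\begin{proof}
Take a pair as in Definition~\ref{D.compatible}. We make the admissible change of Proposition~\ref{P.normal}(i), which we undo at the end of the proof. By part~(iii) of that proposition, we obtain a peeled pair $(g^\circ,\phi^\circ)$ that has the right initial data and solves~\eqref{EKG} to infinite order at $t=0$. Let $H$ be its gauge vector. By Lemma~\ref{L.kinematic}, $H$ satisfies~\eqref{H}, and $(g^\circ,\phi^\circ)$ solves the reduced equations to infinite order at $t=0$.

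Theorems~\ref{T.peel} and~\ref{T.wave} give a peeled solution of the reduced equations in a collar $\{x<x_1\}$, which differs from $(g^\circ,\phi^\circ)$ by flat terms. The classical theory gives a solution with the same Cauchy data in $\{x>x_1/3\}$ for a short time. For small $T$ the two agree on $\{x_1/2<x<2x_1/3\}$, by finite speed of propagation. They therefore define a solution $(g,\phi)$ of the reduced equations on~$\cM_T$.

Let us check its asymptotics. By~\eqref{regular} and~\eqref{ansatz} we have $k=e^{-1}+\cO(x)$, $b=\cO(x^2)$ and $\phi=\cO(x^{\min(\De,2)})$. If $\De>2$ and $\phi=\cO(x^r)$ with $r\geq\frac32$, then~\eqref{redphi} gives
\[
(x\pd_x-\De)(x\pd_x-3+\De)\phi=\cO(x^{r+1})\,.
\]
Repeated use of~\eqref{ODE} then yields $\phi=\cO(x^\De)$. So the pair is asymptotically AdS in all cases. If $\De<\frac32$, then~\eqref{ansatz}, \eqref{rho} and~\eqref{Theta} show that
\[
\phi_-=\lim_{x\to0}x^{-\De}z\,,\qquad \phi_+=\lim_{x\to0}x^{\De-3}\tz\,.
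\]
By the definition of $z$ and $\tz$, the boundary condition holds.

It remains to prove that $Y=0$. This form is flat and satisfies the linear wave equation of Lemma~\ref{L.Bianchi}. It therefore vanishes on $\{x\geq x_1/2\}$ if $T$ is small. Both $C$ and $H$ satisfy~\eqref{H} with the same $b^\circ$, so
\[
Y=\cO(x^{1+\si})\,.
\]
The tensors $\Ric(\bg)$, $x^{-1}\nabla^2x$ and $d\phi\otimes d\phi$ are $\cO(x^{-1})$; for the last one this uses $\De>\frac12$. Give $Y_x$ the weight $2$ and $Y_\mu$ the weight~$3$. By~\eqref{untwist}, the equation of Lemma~\ref{L.Bianchi} takes the form
\[
-\bD_i^*(k^{ij}\bD_jY)=\cO(1)\,\bD_iY+\cO(x^{-1})\,Y\,.
\]
By Lemma~\ref{L.Hardy}(i), the right-hand side is bounded in $\bL$ by $C\|Y\|_{\bE}$. The boundary term $x^{-2}\,k^{xj}\bD_jY\cdot\pd_tY$ is $\cO(x^{2\si-1})$ and tends to zero. Lemma~\ref{L.linear}(i) and Gronwall's inequality give $Y=0$. Hence $(g,\phi)$ solves~\eqref{EKG}.
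\end{proof}

\begin{remark}
The initial data of AdS space are compatible with every $h$ that agrees with $-dt^2+g_{\mathbb S^2}$ to infinite order at $t=0$, and with every $f$ or $B$ such that $f(y)$ or $B(y,0)$ is flat. Thus the theorem describes the response of AdS space to arbitrary sources that are switched on at $t=0$. In addition, every time slice of an asymptotically AdS solution carries compatible data, so the theorem can be applied again from that slice.
\end{remark}

\section{Geometric uniqueness}\label{S.unique}

\begin{theorem}\label{T.unique}
Let $(g_1,\phi_1)$ and $(g_2,\phi_2)$ be asymptotically AdS solutions of~\eqref{EKG} on $\cM_T$ with the same boundary metric, boundary condition and initial data. Then there are $T'>0$ and an admissible map $\Phi:\cM_{T'}\to\cM_T$, equal to the identity on $\{t=0\}$, such that $\Phi^*g_1=g_2$ and $\Phi^*\phi_1=\phi_2$.
\end{theorem}

\begin{proof}
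We shrink the time interval whenever necessary. By Lemma~\ref{L.jets} below, we may assume that the two pairs differ by flat terms. By Proposition~\ref{P.normal}, we may also assume that both are peeled, each with its own $b^\circ$. Let $H$ be the gauge vector of the first pair. Let $b^\circ$ be its component $b$, and let $C$, $k$, $p$, $q$ and $\hb$ refer to the second pair. Both $H$ and $C$ are $\cO(x)$.

\emph{Step 1: The gauge map.} We look for a map $\Phi=(\tx,\ty)$, differing from the identity by flat terms, such that $\Phi_*(g_2,\phi_2)$ has gauge vector~$H$. For $x>0$ this is a semilinear wave system for $\Phi$, which the identity solves to infinite order at $t=0$. Near the boundary we write
\[
\tx=x+\xi^x\,,\qquad \ty=\exp^h_y(\xi^\mu\pd_\mu)\,,
\]
and give $\xi^x$ and $\xi^\mu$ the weights $2$ and~$3$. In this step only, we use the notions of Sections~\ref{S.ineq} and~\ref{S.wave} with the exponent $1$ in place of~$\si$. Thus $\xi\in\cS^2$, and $C$ and $H\circ\Phi$ are tame.

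By~\eqref{Cgeom}, the tangential equations are $\tau_{g_2}(\ty)^\mu=-\tx^2\,H^\mu\circ\Phi$. In terms of $\xi$, the expression $x^{-2}\tau_{g_2}(\ty)$ is the image of $\hb\xi^\mu$ under the differential of the exponential map, plus $-d\ty(C)$, plus a smooth function of $(y,k,\xi,\pd\xi)$ that vanishes when $\xi$ and $\pd\xi$ do. So these equations say that $\hb\xi^\mu\equiv0$.

Let $\Omega:=\tx/x$ and $\hat p:=|d\tx|_k$. The radial equation is
\[
x^{-2}\square_{g_2}\tx=2x^{-1}\big(\hat p^2/\Omega-\hat p\,W\big)-\Omega^2H^x\circ\Phi\,,
\]
where $W$ is evaluated at $(\tx,\phi_2)$. Evaluating it at $(x,\phi_2)$ instead changes this equation by a tame term. Since $x^{-2}\square_{g_2}\tx\equiv q+\hb\xi^x$, we get
\[
\hb\xi^x\equiv2x^{-1}\big[(\hat p^2/\Omega-\hat pW)-(p^2-pW)\big]\,.
\]
The functions $\hat p-p$ and $\Omega-1=\xi^x/x$ are tame. With the present exponent, the product of two tame functions divided by $x$ is tame. So only the linear part of the bracket matters, and it is $(2p-W)(\hat p-p)-p^2(\Omega-1)$. As $2p-W$ and $p-1$ are $\cO(x)$, we conclude that $(\hb+2x^{-2})\,\xi^x\equiv0$.

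By~\eqref{untwist}, we can apply Theorem~\ref{T.wave}(i) with $G^{ij}=k^{ij}I$ and $u^\circ=0$. We obtain a solution with $\bD_x\xi=\cO(x^2)$. Returning to the original value of $\si$, this implies that
\[
\xi^x=\cO(x^2)\,,\qquad \xi^\mu=\cO(x^{2+\si})\,.
\]
We join it to the interior solution as in the proof of Theorem~\ref{T.exist}. For small times, $\Phi$ is a diffeomorphism onto a neighborhood of $\{t=0\}$.

\emph{Step 2: Comparison.} The solution $(\tilde g,\tilde\phi):=\Phi_*(g_2,\phi_2)$ satisfies~\eqref{weak} and $\tilde\phi=\cO(x^\De)$. It has the same boundary values as $(g_2,\phi_2)$, for the reason given in Section~\ref{S.defs}. Its gauge vector is $H$, and $H^x=\cO(x^{1+\si})$, so it satisfies~\eqref{normalized}. By Proposition~\ref{P.normal}(ii), its components $\tilde p$, $\tilde\phi$ and $\tilde a$ are given by~\eqref{ansatz} with a regular unknown. Applying~\eqref{K3} to it and to the first pair, we find
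\[
(\pd_x-2/x)(\tilde b-b^\circ)=\cO(x^{1+\si})\,.
\]
Hence both pairs are peeled with the same~$b^\circ$. Their unknowns differ by flat terms, since $J=I+\cS^\varepsilon$, and they solve the same reduced equations. They agree on $\{x\geq x_1/2\}$ for small times by the classical theory. By Theorems~\ref{T.peel} and~\ref{T.wave}(ii), they agree everywhere.

Finally, $\tilde b=\cO(x^2)$ now holds, and $\tilde b^\mu=(1+\cO(x))\,\pd_x\ty^\mu+\cO(x^2)$. So $\ty=y+\cO(x^3)$, and $\Phi$ is admissible.
\end{proof}

It remains to prove the lemma used at the start of this proof. It says that the isometry provided by the classical theory has the right behavior at the corner.

\begin{lemma}\label{L.jets}
Under the hypotheses of Theorem~\ref{T.unique}, there is an admissible map, equal to the identity on $\{t=0\}$, after which the two pairs differ by flat terms.
\end{lemma}

\begin{proof}
Near $\{t=0,\,x>0\}$ there is a map $\Phi$ that fixes this hypersurface and satisfies $\Phi^*g_1=g_2$ and $\Phi^*\phi_1=\phi_2$. Write $\Phi=(x\Omega,\ty)$ in local coordinates, so that
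\begin{equation}\label{conformal}
\Phi^*\bg_1=\Omega^2\,\bg_2\,.
\end{equation}
By Borel's lemma, it suffices to show that the Taylor coefficients in $t$ of $\Omega-1$ and $\ty-y$ are $\cO(x)$ and $\cO(x^3)$, respectively. Each of them is $\cO(x^{-r})$ for some $r$, as one sees by differentiating the transformation law of the Christoffel symbols at $t=0$.

We first show by induction that all these coefficients are $\cO(x)$. At $t=0$, the differential $d\Phi$ maps the unit normal of $\bg_2$ to that of~$\bg_1$. These normals differ by $\cO(x)$, and their $x$-components are $\cO(x^2)$. This proves the claim for the coefficients of~$t$.

Suppose that the claim holds up to order $n\geq1$, and let $\Omega'$ and $y'$ be the coefficients of $t^{n+1}$ in $\Omega$ and~$\ty$. Restrict~\eqref{conformal} to the level sets of~$x$. The terms that do not involve $\Omega'$ or $y'$ contribute $\cO(x)$. Since $(\bg_1)_{x\mu}=\cO(x^2)$, the coefficient of $t^n$ in the components with an index $t$ gives
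\[
y'=\cO(x)+\cO(x^3)\,\Omega'\,.
\]
The coefficient of $t^{n+1}$ in the components tangent to $S$ gives
\[
\Omega'=\cO(x)+\cO(1)\,(y',\pd_\theta y')+\cO(x)\,(\Omega',\pd_\theta\Omega')\,.
\]
Starting from the bound $\cO(x^{-r})$, each use of these two relations gains a power of $x$, until we reach $\Omega',y'=\cO(x)$. This completes the induction.

The mixed components of~\eqref{conformal} now give $(h+\cO(x))\,\pd_x\ty=\cO(x^2)$, as Taylor series in~$t$. Hence the coefficients of $\ty-y$ are $\cO(x^3)$.
\end{proof}

\end{document}
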